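\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,array}

\newtheorem{theoremI}{Theorem}
\newtheorem{corI}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ha}{\mathbb H}
\newcommand{\G}{\mathbf G}
\newcommand{\aG}{\overline{\mathbf G}}
\newcommand{\hZ}{\widehat Z}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cL}{\mathcal L}
\newcommand{\bs}{\backslash}

\begin{document}
\title{Lattices of minimal covolume in simple Lie groups}
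\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a noncompact simple Lie group, not locally isomorphic to $\SO(m,1)$ or $\SU(m,1)$. We find all lattices of the smallest covolume in $G$ and compute this covolume. They are nonuniform, with exactly two exceptions: $G=\Sp(2,1)$ and $G=\SU(2,2)$. We also find the smallest nonuniform lattices in every such $G$, and the smallest uniform lattice in the real groups of types $B$, $C$, $E_7$, $E_8$, $F_4$, $G_2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem}
This article determines the lattices of minimal covolume in every noncompact simple Lie group that is not locally isomorphic to $\SO(m,1)$ or $\SU(m,1)$. In these groups all lattices are arithmetic \cite{Mar,Cor,GS}. The answer was known for three families: $\Sp(m,1)$ by Emery and Kim \cite{EK}, $\SL_m(\R)$ by Thilmany \cite{Thi}, and $\Sp_{2m}(\R)$ by D\v{z}ambi\'c, Holm and K\"ohl \cite{DHK}. For the two excluded families, which we do not treat, see \cite{Sie,GM,MM} in low dimensions and \cite{Bel,BE,ES} for arithmetic lattices. Lubotzky \cite{Lub} asked whether a lattice of minimal covolume is typically uniform or not. Salehi Golsefidy \cite{SG} showed that in positive characteristic it is nonuniform for most groups. Theorem~\ref{thm:all} answers the question for all the groups considered here.

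Like most of these works we rely on Prasad's volume formula \cite{Pra} and on the methods of Borel and Prasad \cite{BP}. Two points allow us to handle all types together. The first is an exact formula for the index of a principal arithmetic subgroup in its normalizer, which comes from Poitou--Tate duality. The second is a single inequality for class numbers, valid in every degree.

A maximal lattice contains the center, so the problem only depends on the Lie algebra. We therefore take for $G$ the group of $F$-points of an absolutely simple, simply connected algebraic group over $F=\R$ or $\C$. The two families above are excluded throughout. Let $f=[F:\R]$. For this algebraic group let $n$ be the order of the center, $r$ the rank, $m_1,\dots,m_r$ the exponents and $2\delta$ the dimension, and put
\[
C=\prod_{i=1}^r\frac{m_i!}{(2\pi)^{m_i+1}} .
\]
We use Prasad's Haar measure $\mu$, which gives volume $1$ to the compact form of $G$.

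\subsection{The nonuniform case}
Let $\Pi_r(q)=\prod_{j=1}^r(q^j+(-1)^j)$, and define
\begin{gather*}
\lambda^A_m(q)=\tfrac12\prod_{j=1}^m(q^{2j-1}-1),\qquad \lambda^B_r(q)=\tfrac12(q^r-1),\\
\lambda^C_r(q)=\tfrac12\Pi_r(q)\ \ (r\text{ odd}),\qquad
\lambda^C_r(q)=\tfrac12\prod_{j=1}^{r/2}(q^{4j-2}-1)\ \ (r\text{ even}),\\
\lambda^D_r(q)=\frac{(q^r-1)(q^{r-1}-1)}{2(q+1)},\qquad
\lambda^E(q)=\frac{(q^5-1)(q^9-1)(q^{14}-1)}{2(q+1)} .
\end{gather*}
Put $k=\Q$ if $F=\R$, and $k=\Q(\sqrt{-3})$ if $F=\C$. Table~\ref{tab:main} attaches to $G$ a field $\ell$, a number $\lambda_0$, and in some cases a prime $p$. There is a $k$-form of $G$ that is quasi-split at every finite place other than $p$, and whose quasi-split inner form has splitting field $\ell$. In this $k$-group take a principal arithmetic subgroup whose parahoric subgroups all have maximal volume. We denote its normalizer in $G$ by $\Gamma_G$.

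\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{p{7.2cm}ccc}
\hline
$G$&$\ell$&$p$&$\lambda_0$\\ \hline
$\SL_{r+1}(\R)$; $\Sp_{2r}(\R)$; $\Spin(a,b)$, $a-b\equiv0,\pm1\ (8)$; $E_{6(6)}$, $E_{6(-26)}$, $E_{7(7)}$, $E_{7(-25)}$; real forms of $E_8$, $F_4$, $G_2$&$\Q$&--&$1$\\
$\SL_m(\Ha)$&$\Q$&$2$&$\lambda^A_m(2)$\\
$\Spin(a,b)$, $a-b\equiv\pm3\ (8)$&$\Q$&$2$&$\lambda^B_r(2)$\\
$\Sp(a,b)$&$\Q$&$2$&$\lambda^C_r(2)$\\
$\Spin(a,b)$, $a-b\equiv4\ (8)$&$\Q$&$2$&$\lambda^D_r(2)$\\
$\Spin^*(2r)$, $r\ge6$ even&$\Q$&$2$&$\lambda^C_{r-1}(2)$\\
$E_{7(-5)}$&$\Q$&$2$&$\lambda^E(2)$\\ \hline
$\SU(a,b)$, $a-b\not\equiv2\ (4)$; $\Spin(a,b)$, $a-b\equiv2\ (4)$; $E_{6(2)}$, $E_{6(-14)}$&$\Q(\sqrt{-3})$&--&$1$\\
$\SU(a,b)$, $a-b\equiv2\ (4)$, $a+b=2m$&$\Q(\sqrt{-3})$&$3$&$\lambda^B_m(3)$\\
$\Spin^*(2r)$, $r\ge5$ odd&$\Q(\sqrt{-1})$&$2$&$\lambda^C_{r-1}(2)$\\ \hline
complex groups&$k$&--&$1$\\ \hline
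\end{tabular}
\medskip
\caption{The data defining $\Gamma_G$}\label{tab:main}
\end{table}

The covolume involves three more quantities $s$, $z$ and $\cL$. If $\ell=k$, set $s=0$, $z=n$ and $\cL=\prod_i\zeta_k(m_i+1)$. If $\ell/k$ is quadratic, set
\[
(s,z)=\big(\tfrac{r(r+3)}2,1\big),\quad\big(\tfrac{(r-1)(r+2)}2,2\big),\quad(2r-1,2),\quad(26,1)
\]
in the respective types $A_r$ with $r$ even, $A_r$ with $r$ odd, $D_r$, $E_6$. In $\cL$ one then replaces $\zeta_k$ by $\zeta_\ell/\zeta_k$ at the even exponents (types $A_r$, $E_6$), or at one exponent equal to $r-1$ (type $D_r$). We write $D_K$ for the absolute value of the discriminant of a number field $K$.

\begin{theoremI}\label{thm:nonunif}
The lattice $\Gamma_G$ is nonuniform, and no nonuniform lattice of $G$ has smaller covolume. One has
\[
\mu(\Gamma_G\bs G)=\frac zn\,D_\ell^{s/2}\,C\,\cL\,\lambda_0\quad(F=\R),\qquad
\mu(\Gamma_G\bs G)=\frac1n\,3^\delta\, C^2\cL\quad(F=\C).
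\]
The nonuniform lattices of this covolume form a single conjugacy class, unless $G=\SU(a,b)$ with $a+b$ odd. In that case they form exactly two classes, and no automorphism of $G$ exchanges them.
\end{theoremI}

For $G=\Sp(m,1)$ this is \cite[Theorems 1 and 2]{EK}. Emery and Kim ask for a concrete description of their lattice when $m$ is odd. Proposition~\ref{prop:hurwitz} provides one, for all $\Sp(a,b)$.

\subsection{The uniform case}
For certain real groups $G$ we define a lattice $\Delta_G$ in the same way as $\Gamma_G$. We now use a group over $k=\Q(\sqrt5)$ that is compact at the second real place.

For $G=\SU(2,2)$ we take the special unitary group of the hermitian form $\langle1,1,\frac{1-\sqrt5}2,\frac{1-\sqrt5}2\rangle$ over $\ell=\Q(e^{2\pi i/5})$. It is quasi-split at all finite places.

For $G$ of type $B$, $C$, $E_7$, $E_8$, $F_4$ or $G_2$ we take a group that splits at all finite places, and put $\lambda_1=1$, with the following exceptions. If $G$ is
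\[
\Spin(a,b)\ \text{($a$ odd, $b\equiv2\bmod4$)},\qquad \Sp_{2r}(\R),\qquad E_{7(7)}\text{ or }E_{7(-25)},
\]
the group is nonsplit exactly at the finite place $(2)$, and $\lambda_1$ is respectively $\lambda^B_r(4)$, $\lambda^C_r(4)$, $\lambda^E(4)$.

\begin{theoremI}\label{thm:all}
If $G$ is neither $\Sp(2,1)$ nor $\SU(2,2)$, every uniform lattice of $G$ has strictly larger covolume than $\Gamma_G$. The lattices of minimal covolume in $G$ are then those of Theorem~\ref{thm:nonunif}.

For $G=\Sp(2,1)$ and $G=\SU(2,2)$ the uniform lattice $\Delta_G$ is, up to conjugacy, the only lattice of minimal covolume. The ratio $\mu(\Delta_G\bs G)/\mu(\Gamma_G\bs G)$ equals $134/875$ and $9/25$ respectively.
\end{theoremI}

The first exception was found in \cite{EK}. The theorem shows that $\SU(2,2)\cong\Spin(4,2)$ is the only simple group of higher rank whose smallest lattice is uniform. The next result extends \cite[Theorem 3]{EK}.

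\begin{theoremI}\label{thm:unif}
Let $G$ be a real group of type $B$, $C$, $E_7$, $E_8$, $F_4$ or $G_2$. Up to conjugacy, $\Delta_G$ is the only lattice of the smallest covolume among the uniform lattices of $G$, and
\[
\mu(\Delta_G\bs G)=\lambda_1\prod_{i=1}^r\tfrac14\,\big|\zeta_{\Q(\sqrt5)}(-m_i)\big| .
\]
\end{theoremI}

For the remaining groups, apart from $\SU(2,2)$, we do not identify the smallest uniform lattice. We only prove that it is larger than $\Gamma_G$. For $G=\SL_{r+1}(\R)$ we quote \cite{Thi}: up to automorphism, $\SL_{r+1}(\Z)$ is the only lattice of minimal covolume.

\subsection{Numerical values}
If $G$ has a compact Cartan subgroup, then $|\chi(\Gamma)|=\chi(X_u)\,\mu(\Gamma\bs G)$, where $X_u$ is the compact dual of the symmetric space $X$ of $G$ \cite[\S4]{BP}. For instance:
\[
\renewcommand{\arraystretch}{2.1}
\begin{array}{lccc}
\hline
G&\SU(2,2)&G_{2(2)}&\Sp(2,2)\\ \hline
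\chi(\Gamma_G)&\dfrac1{17280}&\dfrac1{4032}&\dfrac1{2^{15}\cdot3\cdot5^2}\\
\chi(\Delta_G)&\dfrac1{48000}&\dfrac{67}{100800}&\dfrac{19^2\cdot67}{2^{14}\cdot3^4\cdot5^4\cdot7}\\[6pt] \hline
\end{array}
\]
For $G=F_{4(-20)}$, the isometry group of the octonionic hyperbolic plane, the smallest Euler characteristic of a lattice is $691/(2^{15}\cdot3^5\cdot5^2\cdot7^2\cdot13)$.

\subsection{Locally symmetric orbifolds}
The full isometry group of $X$ is $\Aut(G)$. The theorems carry over to it.

\begin{corI}\label{cor:orb}
Up to isometry there is exactly one $X$-orbifold of minimal volume, except for $G=\SU(a,b)$ with $a+b$ odd, where there are two. It is the quotient of $X$ by the normalizer in $\Aut(G)$ of a lattice of minimal covolume in $G$. It is compact if and only if $G$ is $\Sp(2,1)$ or $\SU(2,2)$.
\end{corI}

\subsection{Outline}
Sect.~\ref{sec:arith} recalls the classification of the lattices. Sect.~\ref{sec:local} contains the local computations, and Sect.~\ref{sec:vol} the formula for the covolume of a maximal lattice. Sect.~\ref{sec:herm} describes $\Gamma_G$ for $G=\Sp(a,b)$. Minimality is proved in Sect.~\ref{sec:min} and uniqueness in Sect.~\ref{sec:unique}.

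\section{Arithmetic subgroups in $G$}\label{sec:arith}

\subsection{Admissible groups}
From now on $k$ is any number field, of degree $d$. An absolutely simple, simply connected $k$-group $\G$ is \emph{admissible} if $\G(k_{v_0})\cong G$ at one infinite place $v_0$, and $\G(k_v)$ is compact at the other $d-f$ infinite places, which must be real.

Let $Z$ be the center of $\G$, let $\hZ$ be its character group, and put $\aG=\G/Z$. Let $\mathcal G$ be the quasi-split inner form of $\G$, and $\ell$ its splitting field. For triality forms, $\ell$ denotes a cubic subextension of the splitting field, and $s=7$. Put $\dd=D_\ell/D_k^{[\ell:k]}$ and $z=|\hZ(k)|$; this agrees with the values of $z$ given above. We call $\G$ \emph{inner} if $\ell=k$ and \emph{outer} otherwise. The compact groups of types $A_r$, $D_{2m+1}$ and $E_6$ are outer, so in these types $\G$ is outer as soon as $d>f$.

Let $P=(P_v)$ be a coherent collection of parahoric subgroups $P_v\subset\G(k_v)$. The associated \emph{principal} arithmetic subgroup is $\Lambda_P=\G(k)\cap\prod_vP_v$, and we write $\Gamma_P$ for its normalizer in $G$. By arithmeticity and \cite[Prop.~1.4]{BP}, every lattice of $G$ is contained in some $\Gamma_P$. It is nonuniform exactly when $\G$ is $k$-isotropic, which forces $d=f$.

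\subsection{Local invariants}
An inner twist of $\mathcal G$ has at each place an invariant $t_v\in\Hom(\hZ(k_v),\Q/\Z)$, given by its Tits algebras. We use the following facts (see \cite[\S\S1--2]{Kot} and \cite[Ch.~6]{PR}).
\begin{itemize}
\item For $v$ finite, $t_v$ identifies $H^1(k_v,\overline{\mathcal G})$ with $\Hom(\hZ(k_v),\Q/\Z)$. In particular, $t_v=0$ if and only if the twist is quasi-split at $v$.
\item The map $H^1(k,\overline{\mathcal G})\to\bigoplus_vH^1(k_v,\overline{\mathcal G})$ is injective. Its image is defined by the reciprocity law
\begin{equation}\label{eq:rec}
\textstyle\sum_vt_v=0\quad\text{on }\hZ(k).
\end{equation}
\end{itemize}
At a real place, $t_v\ne0$ means that the group has an irreducible representation of quaternionic type. This happens exactly for the following groups, where $b=0$ is allowed:
\begin{center}
$\SL_m(\Ha)$; \ $\SU(a,b)$ with $a-b\equiv2\ (4)$; \ $\Spin(a,b)$ with $a-b\equiv3,4,5\ (8)$;\\
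$\Sp(a,b)$; \ $\Spin^*(2r)$; \ $E_{7(-5)}$; \ compact $E_7$.
\end{center}
In type $D_r$, let $\omega\in\hZ$ be the class of the vector representation. Then $t_v(\omega)=0$ for $\Spin(a,b)$, and $t_v(\omega)\ne0$ for $\Spin^*(2r)$. If $\ell/k$ is quadratic, $\hZ(k)=\{0,\omega\}$.

It follows that Table~\ref{tab:main} lists a prime $p$ exactly when $t_{v_0}$ is nonzero on $\hZ(\Q)$. In these cases $\hZ(\Q_p)=\hZ(\Q)$. So the group defining $\Gamma_G$ exists, and \eqref{eq:rec} determines its invariant $t_p$. Likewise, the exceptions in the definition of $\Delta_G$ are the groups $G$ whose invariant differs from that of the compact form. For these, every admissible group over a real quadratic field is nonsplit at some finite place.

\subsection{Isotropy}
\begin{lemma}\label{lem:iso}
The lattice $\Gamma_G$ is nonuniform. If $G$ is as in Theorem~\ref{thm:unif}, all lattices defined over $\Q$ are nonuniform.
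\end{lemma}
\begin{proof}
Varieties of parabolic subgroups satisfy the Hasse principle \cite{Har}. So we only need a type of proper parabolic subgroup that is defined over $k$ and occurs at every place. If $\G$ is quasi-split at all finite places, any type that occurs at $v_0$ will do, because $\ell\otimes k_{v_0}$ is a field. Otherwise, the real and $p$-adic Tits indices show that the following nodes (in Bourbaki's numbering) are distinguished everywhere: $\alpha_2$ for type $C_r$, for $\SL_m(\Ha)$ and for $\Spin^*(2r)$; $\alpha_1$ for $\Spin(a,b)$ and for type $E_7$; and $\{\alpha_1,\alpha_r\}$ for $\SU(a,b)$.
\end{proof}

\section{Parahoric subgroups and Galois cohomology}\label{sec:local}

In this section $v$ is a finite place. Its residue field has $q$ elements, $I$ is the inertia group, and $\widehat k_v$ is the maximal unramified extension of $k_v$. Our references for Bruhat--Tits theory are \cite{Tit,KP}.

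\subsection{The action on the local diagram}
Let $\Omega_v$ be the group of Frobenius-fixed elements of $\Hom(\hZ^I,\Q/\Z)$. It is dual to the group $H^1_{\rm nr}(k_v,\hZ)$ of unramified classes, and has order $|\hZ(k_v)|$. It acts faithfully on the affine Dynkin diagram of $\G$ over $\widehat k_v$. The group $\aG(k_v)$ acts on this diagram through the Kottwitz homomorphism $\kappa:\aG(k_v)\to\Omega_v$, which is onto \cite[Ch.~11]{KP}. The connecting map $\partial:\aG(k_v)\to H^1(k_v,Z)$ is also onto, by Kneser's theorem. Let $U_v\subset H^1(k_v,Z)$ be the annihilator of $H^1_{\rm nr}(k_v,\hZ)$ under the Tate pairing.

\begin{lemma}\label{lem:kott}
The map $\kappa$ induces an isomorphism $H^1(k_v,Z)/U_v\cong\Omega_v$. Moreover $|U_v|=|Z(k_v)|\cdot\|n\|_v^{-1}$.
\end{lemma}
\begin{proof}
Let $\chi\in\hZ^I$ and $g\in\aG(k_v)$. The class $\chi_*(\partial g)\in H^1(\widehat k_v,\mu_n)=\widehat k_v^\times/(\widehat k_v^\times)^n$ has a valuation in $\Z/n$. Up to sign, this valuation is $n$ times the Tate pairing of $\partial g$ with the unramified class sending Frobenius to $\chi$.

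We claim that it is also $\pm n\,\kappa(g)(\chi)$. To see this we work over $\widehat k_v$, where $\G$ is quasi-split. Both expressions are homomorphisms that vanish on the image of $\G(\widehat k_v)$. So we may assume that $g$ lies in the maximal torus of a Borel subgroup of $\aG$. The minuscule (or zero) weight $\eta$ that restricts to $\chi$ is $I$-invariant, and $\chi_*(\partial g)$ is the class of $(n\eta)(g)$. The claim is now the defining property of the Kottwitz homomorphism of a torus. This proves the first assertion.

By local duality, $|U_v|=|H^1(k_v,\hZ)|/|H^0(k_v,\hZ)|$. Tate's Euler characteristic formula gives the second assertion.
\end{proof}

\subsection{The local factors}
For a parahoric subgroup $P_v$, let $w(P_v)$ be the part prime to $q$ of the order of its finite reductive quotient. Call $P_v$ \emph{standard} if $\G$ is quasi-split over $k_v$ and $P_v$ is special, and moreover hyperspecial when $\G$ splits over $\widehat k_v$. The standard subgroups form one $\aG(k_v)$-conjugacy class, except in ramified type ${}^2A_{2m}$, where they form two. They all have the same value $w_0$ of $w$. If $\G$ is not quasi-split, $w_0$ refers to $\mathcal G$.

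Prasad's local factor can be written as $e(P_v)=\cL_v\,w_0/w(P_v)$, where $\cL_v>1$ is the factor of a standard subgroup of $\mathcal G(k_v)$. We have $\prod_v\cL_v=\cL$, which also defines $\cL$ for triality forms. Let $\Omega(P_v)\subset\Omega_v$ be the stabilizer of the type of $P_v$, and set
\[
\lambda(P_v)=\frac{w_0}{w(P_v)\,|\Omega(P_v)|}.
\]

\begin{lemma}\label{lem:ge1}
If $P_v$ is standard, then $\lambda(P_v)=1$. Otherwise $\lambda(P_v)>1$, except for the anisotropic group of type $A_2$ with $q=2$, where $\lambda(P_v)=1$.
\end{lemma}
\begin{proof}
A standard type has trivial stabilizer, which gives the first claim.

Suppose that $\G$ is of inner type $A_{n-1}$ over $k_v$, given by a division algebra of index $y$. A maximal $P_v$ has $|\Omega(P_v)|=y$. A nonmaximal one has index $>n/y$ in a maximal one, and $|\Omega(P_v)|\le n$. Hence
\begin{equation}\label{eq:innerA}
\lambda(P_v)\ge\frac1y\prod_{j\le n,\ y\nmid j}(q^j-1),
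\end{equation}
with equality exactly for the maximal $P_v$. As $n\ge3$, this settles the present case.

In general let $r_v$ be the rank of $\G$ over $\widehat k_v$. By \cite[Prop.~2.10]{Pra}, a nonstandard $P_v$ satisfies $e(P_v)\ge q^{r_v+1}/(q+1)$. Also $\cL_v^{-1}\ge\prod_{j\ge2}(1-2^{-j})>0.57$. Thus
\[
\lambda(P_v)>0.57\cdot2^{r_v+1}/(3|\Omega_v|).
\]
This exceeds $1$ if $|\Omega_v|=1$ and $r_v\ge2$, if $|\Omega_v|=2$ and $r_v\ge3$, and if $|\Omega_v|\le4\le r_v$. Only type $C_2$ and the ramified types ${}^2A_2$, ${}^2A_3$ remain. There $|\Omega_v|\le2$, and a nonstandard $P_v$ has $w_0/w(P_v)\ge\min(q+1,q^2-1)\ge3$.
\end{proof}

\subsection{The non-quasi-split local factors}
For the classical groups, the factors of the stabilizers of maximal lattices are computed in \cite{GHY}. We need to minimize $\lambda$ over all parahoric subgroups. We call a bound \emph{sharp} if equality holds exactly for the parahoric subgroups of maximal volume, and these form one $\aG(k_v)$-conjugacy class.

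\begin{lemma}\label{lem:local}
Suppose that $t_v\neq0$. According to the type of $\G$ over $k_v$, the following bounds hold for $\lambda=\lambda(P_v)$.
\begin{enumerate}
\item[(a)] Inner $A_{2m-1}$, $m\ge3$, of index $y$. If $y=2$, then $\lambda\ge\lambda^A_m(q)$, sharp. If $y>2$ is even, then $\lambda>\lambda^A_m(q)$. If $q\ge5$, then $\lambda>3^m$ for every $y>1$.
\item[(b)] $B_r$, or ramified ${}^2A_{2r-1}$: $\lambda\ge\lambda^B_r(q)$, sharp.
\item[(c)] $C_r$, or ramified ${}^2D_{r+1}$: $\lambda\ge\lambda^C_r(q)$, sharp.
\item[(d)] Unramified ${}^2A_{2m-1}$, $m\ge3$: $\lambda\ge(q^{2m}-1)/(q+1)$.
\item[(e)] Inner $D_r$, with $t_v(\omega)=0$ or $r=4$: $\lambda\ge\lambda^D_r(q)$, sharp.
\item[(f)] Inner or unramified $D_r$, $r\ge5$, with $t_v(\omega)\ne0$. In outer type, $\lambda\ge\Pi_{r-1}(q)$. In inner type with $r$ odd, $\lambda>\Pi_{r-1}(q)/3$. In inner type with $r$ even, $\lambda\ge\lambda^C_{r-1}(q)$, sharp.
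\item[(g)] $E_7$: $\lambda\ge\lambda^E(q)$, sharp.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:innerA}. For even $y>2$, the product contains the extra factors with $j=2,4,\dots,y-2$, and $3^{y/2-1}>y/2$. For $q\ge5$, use $(5^{2m-1}-1)/2m>3^m$.

In the other cases, the maximal parahoric subgroups are obtained by deleting one Frobenius orbit from the affine diagram \cite[\S\S3.5, 4]{Tit}. Passing to a proper parahoric subgroup divides $w$ by at least $3$. In (b)--(e) and (g), the order of $\Omega(P_v)$ varies by a factor of at most $2$, since the twisting element of $\Omega_v$ fixes every type in case (e). In these cases it is therefore enough to consider maximal $P_v$. Put
\[
c_i=\prod_{j=1}^i(q^{2j}-1),\qquad u_i=\prod_{j=1}^i(q^j-(-1)^j),\qquad o_i=(q^i+1)c_{i-1}.
\]
These are the values of $w$ for $\Sp_{2i}$ (or $\SO_{2i+1}$), for $\mathrm U_i$, and for the nonsplit $\SO_{2i}$. A tilde means that $q$ is replaced by $q^2$. In (b), (c) and (g) we always have $|\Omega(P_v)|=2$.

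(b) Here $w_0=c_r$, and $w=o_ic_{r-i}$ with $1\le i\le r$. So $w_0/w=(q^i-1)\,c_r/(c_ic_{r-i})$. This is $q^r-1$ for $i=r$, and at least $q^{2i(r-i)}\ge q^r$ otherwise.

(c) Here $w_0=c_r$, and $w=u_i\tilde c_j$ with $i+2j=r$. The step $(i,j)\to(i+2,j-1)$ multiplies $w$ by $u_{i+2}/(u_i(q^{4j}-1))$, which increases strictly with $i$. So $w$ can only be maximal at $j=0$ or $j=\lfloor r/2\rfloor$. Comparing factors gives $u_{2m}<\tilde c_m$ and $u_{2m+1}>u_1\tilde c_m$. The maximum is thus $\tilde c_{r/2}$ for $r$ even and $u_r$ for $r$ odd.

(d) Here $w_0/w=u_{2m}/(u_iu_{2m-i})$, with $i$ odd and, up to $\Omega_v$, $i\le m$. For $i=1$ this is $(q^{2m}-1)/(q+1)$, and $\Omega(P_v)=1$. The quotient increases with $i$, and it more than doubles from $i=1$ to $i=3$.

(e) For $r=4$, triality reduces us to $t_v(\omega)=0$. We have $w_0=(q^r-1)c_{r-1}$ and $w=o_io_{r-i}$, where $1\le i\le r/2$ up to $\Omega_v$. For $i=1$ the stabilizer has order $2$, and $\lambda=\lambda^D_r(q)$. The step $i\to i+1$ divides $w$ by
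\[
\frac{(q^{r-i}+1)(q^{r-i-1}-1)}{(q^{i+1}+1)(q^i-1)} .
\]
This is greater than $1$, and greater than $2$ for $i=1$.

(f) Frobenius reverses the diagram. A maximal $P_v$ has reductive quotient isogenous to the product of $\mathrm U_i$ and a form of $\SO_{2j}$ over $\mathbb F_{q^2}$, where $i+2j=r$. For $j\ge1$ we have $w\le u_i\tilde o_j$, and we claim that $u_i\tilde o_j<u_r/2$. For $j=1$ this follows from $u_r/u_{r-2}>2(q^2+1)$. For $j\ge2$,
\[
\frac{u_r}{u_i\tilde o_j}\ge\frac{u_{2j}}{\tilde o_j}=(q^{2j}-1)\prod_{h=1}^j\frac{q^{2h-1}+1}{q^{2h}+1}>\frac{q^{2j}-1}{q^j}>2 .
\]
So every parahoric subgroup has $w<u_r/2$, except the maximal ones with $j=0$. When these exist, they have two types, which are exchanged by $\Omega_v$. In all cases we get $\lambda\ge2w_0/(|\Omega_v|u_r)$, with equality exactly for these two types. They do exist in inner type with $r$ even. Now $w_0=(q^r-1)c_{r-1}$ and $|\Omega_v|=4$ in inner type, while $w_0=(q^r+1)c_{r-1}$ and $|\Omega_v|=2$ in outer type. Since $c_{r-1}/u_{r-1}=\Pi_{r-1}(q)$, the bounds follow.

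(g) One vertex has reductive quotient ${}^2E_6\cdot\mathrm U_1$. It gives $\lambda=\lambda^E(q)$ and $w>q^{43}/2$. The other four quotients have at most $28$ positive roots, so that $w\le q^{28}(q+1)^7<q^{43}/2$.
\end{proof}

All these bounds increase strictly with $q$. For even $r\ge4$ we have
\begin{equation}\label{eq:PiC}
\frac{\Pi_r(q)}{2\lambda^C_r(q)}=\prod_{j=1}^{r/2}\frac{q^{2j}+1}{q^{2j-1}+1}>3 .
\end{equation}
Combined with (c) and (f), this shows that in type $D_r$ with $r\ge5$,
\begin{equation}\label{eq:vec}
t_v(\omega)\ne0\ \Longrightarrow\ \lambda(P_v)\ge\lambda^C_{r-1}(q).
\end{equation}
We shall also use the elementary bounds $\lambda^A_m(2)<2^{m^2-2}$, $\lambda^D_r(2)<4^r/12$, $\Pi_r(q)<q^{r(r+1)/2}$ and $\Pi_r(2)\ge2^{r(r+1)/2-1}$.

\section{Principal arithmetic subgroups and volumes}\label{sec:vol}

\subsection{The index computation}
Let $H\subset H^1(k,\hZ)$ be the group of classes that are unramified at every finite place. No condition is imposed at infinity.

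\begin{prop}\label{prop:index}
There is a subgroup $H_P\subset H$ such that
\[
[\Gamma_P:\Lambda_P]=\frac{n^f\,|H_P|}{z}\prod_{v\nmid\infty}|\Omega(P_v)| .
\]
\end{prop}
\begin{proof}
For $v$ finite, let $L_v\subset H^1(k_v,Z)$ be the preimage of $\Omega(P_v)$. For $v$ infinite, let $L_v=0$. Let $A_P\subset H^1(k,Z)$ be the group of classes that lie in $L_v$ at every place. Rohlfs' exact sequence \cite[Prop.~2.9]{BP} gives
\[
[\Gamma_P:\Lambda_P]=|Z(F)/Z(k)|\cdot|A_P|.
\]
Here we use that a class which is trivial at infinity comes from $\aG(k)$, by the Hasse principle for $\G$, and that $\partial$ vanishes at the compact places.

Let $H_P\subset H^1(k,\hZ)$ be defined by the annihilators $L_v^\perp$. Since $L_v\supset U_v$ for $v$ finite, $H_P$ is contained in $H$. The Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} states that
\[
\frac{|A_P|}{|H_P|}=\frac{|Z(k)|}{|\hZ(k)|}\prod_v\frac{|L_v|}{|Z(k_v)|}.
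\]
By Lemma~\ref{lem:kott} and the product formula, the finite places contribute $n^d\prod|\Omega(P_v)|$ to the last product. The infinite places contribute $|Z(F)|^{-1}n^{f-d}$.
\end{proof}

\subsection{The covolume of $\Gamma_P$}
Prasad's formula \cite[Theorem~3.7]{Pra} reads
\[
\mu(\Lambda_P\bs G)=D_k^\delta\,\dd^{s/2}\,C^d\prod_ve(P_v).
\]
Write $\nu=n^f\mu(\Gamma_P\bs G)$ and $\lambda_P=\prod_v\lambda(P_v)$, so that $\lambda_P\ge1$. Proposition~\ref{prop:index} gives
\begin{equation}\label{eq:nu}
\nu=\frac z{|H_P|}\,D_k^\delta\,\dd^{s/2}\,C^d\,\cL\,\lambda_P .
\end{equation}
Let $h^+_K$ be the narrow class number of a field $K$. Put $\epsilon=0$ if $n=1$, $\epsilon=2$ in type $D_r$ with $r$ even, and $\epsilon=1$ otherwise.

\begin{lemma}\label{lem:H}
If $\G$ is inner, then $|H|\le(h_k^+)^\epsilon$. If $\G$ is outer, then $|H|\le z\,h_\ell^+$. If moreover $\ell/k$ ramifies at a finite place, then $|H|\le h_\ell^+$.
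\end{lemma}
\begin{proof}
In the inner case $H=\Hom(\mathrm{Cl}^+_k,\hZ)$, where $\mathrm{Cl}_k^+$ is the narrow class group.

In outer type $D_r$ with $r$ even, triality included, $\hZ$ is a direct summand of the module induced from $\Z/2$ over $\ell$. By Shapiro's lemma, $H$ embeds in $\Hom(\mathrm{Cl}_\ell^+,\Z/2)$.

In the other outer types, $\hZ$ is cyclic and $\ell/k$ is quadratic. Restriction maps $H$ to $\Hom(\mathrm{Cl}_\ell^+,\hZ)$. Its kernel lies in $H^1(\Gal(\ell/k),\hZ)$, which has order at most $z$ because a finite module has Herbrand quotient $1$. If an inertia group maps onto $\Gal(\ell/k)$, inflation to it is injective, and the kernel is trivial.
\end{proof}

In particular $H=0$ for the groups that define $\Gamma_G$ and $\Delta_G$. Denote by $\nu_0$ and $\nu_1$ the values of $\nu$ for these two lattices. The covolumes in Theorems~\ref{thm:nonunif} and \ref{thm:unif} now follow from \eqref{eq:nu}, Lemmas~\ref{lem:ge1} and \ref{lem:local}, and the functional equation.

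For $G=\SU(2,2)$ the functional equation turns \eqref{eq:nu} into
\[
\nu=2^{1-3d}\,|\zeta_k(-1)\cdot(\zeta_\ell/\zeta_k)(-2)\cdot\zeta_k(-3)| .
\]
The three absolute values are $\frac1{12},\frac29,\frac1{120}$ for $\Gamma_G$, and $\frac1{30},\frac45,\frac1{60}$ for $\Delta_G$. Therefore
\begin{equation}\label{eq:su22}
\nu_0=1/25920,\qquad\nu_1=1/72000 .
\end{equation}

\section{Stabilizers of hermitian lattices}\label{sec:herm}

Let $\mathscr H$ be the ring of Hurwitz integers, and $\varpi=1+i$. Let $a\ge b\ge1$ and $r=a+b\ge3$. We put a hermitian form of signature $(a,b)$ on $L=\mathscr H^r$. If $r$ is odd, it is diagonal with entries $\pm1$. If $r$ is even, it is the orthogonal sum of
\[
b\text{ copies of }\begin{pmatrix}0&\varpi\\ \overline\varpi&0\end{pmatrix}
\quad\text{and}\quad
\frac{a-b}2\text{ copies of }\begin{pmatrix}2&\varpi\\ \overline\varpi&2\end{pmatrix}.
\]
The latter modules are maximal lattices in Shimura's sense (see \cite{GHY}). The case of odd $r$ and $b=1$ in the next statement is due to Emery and Kim.

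\begin{prop}\label{prop:hurwitz}
For $G=\Sp(a,b)$, the lattice $\Gamma_G$ is generated by the unitary group $\mathrm U(L)$ and the scalar matrix $\varpi/\sqrt2$.
\end{prop}
\begin{proof}
The algebra $\mathscr H\otimes\Q$ ramifies exactly at $2$ and $\infty$. If $r$ is odd, $L$ equals its dual $L^\#$. If $r$ is even, each block is $\varpi$ times an element of $\mathrm{GL}_2(\Z[i])$, so that $L=L^\#\varpi$. In both cases $L$ is self-dual at the odd primes, where its stabilizer is hyperspecial.

At the prime $2$, the maximal parahoric subgroups are the stabilizers of the lattices $M$ with $M^\#\varpi\subset M\subset M^\#$. The reductive quotient is $\mathrm U_{r-2j}(\mathbb F_2)\times\Sp_{2j}(\mathbb F_4)$, where $2j=\dim_{\mathbb F_4}M^\#/M$ \cite{BT}. For $L$ we have $j=0$ if $r$ is odd and $j=r/2$ if $r$ is even. By the proof of Lemma~\ref{lem:local}(c), this is the subgroup of maximal volume.

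So $\mathrm U(L)$ is the principal subgroup that defines $\Gamma_G$. It has index $2$ in $\Gamma_G$ by Proposition~\ref{prop:index}. The scalar $\varpi/\sqrt2$ commutes with the Gram matrix and normalizes $\mathscr H$. Hence it is an element of $\Gamma_G$ outside $\mathrm U(L)$.
\end{proof}

\section{The minimality of $\Gamma_G$ and $\Delta_G$}\label{sec:min}

We say that $\Gamma_P$ \emph{has the data of} $\Gamma_G$ (or of $\Delta_G$) if $k$, $\ell$ and the non-quasi-split finite place, if any, are as in the definition of that lattice, and all $P_v$ have maximal volume. By Thilmany's theorem we may assume in this section that $G\ne\SL_{r+1}(\R)$.

\subsection{Discriminants and class numbers}
Let $K$ be a number field of degree $N\geq2$, with root discriminant $\varrho=D_K^{1/N}$. We use the following unconditional facts \cite{Odl,Poi,Dia}.
\begin{itemize}
\item Poitou's inequality: $\log\varrho\ge3.1082-6.8605\,N^{-2/3}$.
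\item For $N=2,\dots,6$ the smallest values of $D_K$ are $3$, $23$, $117$, $1609$, $9747$. One has $\varrho>5.6$, $6.5$, $7.4$, $9.3$ for $N\ge7$, $10$, $12$, $22$ respectively.
\item A quartic field with exactly one complex place has $D_K\ge275$.
\item If $K$ is totally real, then $D_K\ge725$ for $N=4$, and $\varrho>6.5$ for $N\ge5$.
\item The first real quadratic discriminants are $5,8,12,13,17$, and the first four have $h^+=1,1,2,1$. The first totally real cubic discriminants are $49,81,148$, and the first two have $h^+=1$.
\end{itemize}
They imply:
\begin{align}
D_K^2&\ge9\cdot39^{N-2}&&\text{for all }K,\label{eq:d1}\\
\varrho^{2j}&\ge117\cdot81^{j-2}&&\text{if }N\ge2j\ge4,\label{eq:d2}\\
D_K&\ge23\cdot7^{N-3}&&\text{if $N\ge3$ and $K$ has one complex place},\label{eq:d3}\\
D_K&\ge725\cdot7^{N-4}&&\text{if $N\ge4$ and $K$ is totally real}.\label{eq:d4}
\end{align}
For $K$ imaginary quadratic we also have $h_K\le D_K/3$, by counting reduced forms.

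The next lemma uses the familiar device of applying discriminant bounds to the Hilbert class field (compare \cite{Odl,PY}). Put $\Phi(K)=D_K^2/h_K^+$.

\begin{lemma}\label{lem:class}
We have $\Phi(K)\ge9\cdot39^{N-2}$. If $K$ is totally complex and $N\ge4$, we also have $\Phi(K)\ge500\cdot70^{N-4}$.
\end{lemma}
\begin{proof}
If $h^+_K=1$, use \eqref{eq:d1} and \eqref{eq:d2}. Assume $h_K^+\ge2$. The narrow Hilbert class field has degree $Nh_K^+\ge2N$ and root discriminant $\varrho$. So $\varrho^{2N}\ge117\cdot81^{N-2}$ by \eqref{eq:d2}, and in particular $\varrho>3$.

Suppose that $\varrho\le20$. Poitou's inequality for the class field gives
\[
Nh_K^+\le\Big(\frac{6.8605}{3.1082-\log\varrho}\Big)^{3/2}\le1.2\,\varrho^2 .
\]
Indeed, the middle term divided by $\varrho^2$ is a log-convex function of $\log\varrho$, and it is below $1.2$ at $\varrho=3$ and at $\varrho=20$. Hence $\Phi(K)\ge N\varrho^{2N-2}/1.2$. This is at least $18$ for $N=2$, at least $1100$ for $N=3$, and at least $31000\cdot81^{N-4}$ for $N\ge4$. Both claims follow in this case.

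Suppose that $\varrho>20$, and let $(r_1,r_2)$ be the signature of $K$. Every ideal class contains an integral ideal of norm at most $M=(N!/N^N)(4/\pi)^{r_2}\sqrt{D_K}$. So $h_K\le M^2\zeta_K(2)$. Now use
\[
h_K^+\le2^{r_1}h_K,\qquad\zeta_K(2)\le(\pi^2/6)^N,\qquad(N!/N^N)^2\le Ne^{2-2N}.
\]
We get $\Phi(K)\ge44.9^N/(7.4N)$ in general, and $\Phi(K)\ge70.5^N/(7.4N)$ if $r_1=0$. The claims follow from $(1+x)^N\ge Nx$.
\end{proof}

We also need upper bounds for $\cL$. Let $\psi_3$, $\psi_4$ be the characters of $\Q(\sqrt{-3})$, $\Q(\sqrt{-1})$. Their alternating series give, for $j\ge2$,
\[
1-2^{-j}<L(j,\psi_3)<L(j,\psi_4)<1 .
\]
We have $\prod_{j\ge2}\zeta(j)<2.3$, $\prod_{j\ge1}\zeta(2j)<1.83$, $L(2,\psi_3)<0.79$ and $L(3,\psi_3)<0.89$. It follows that $\Gamma_G$ has
\[
\cL<2.3\ \ (\ell=\Q),\qquad\cL<1.83\ \ (F=\R,\ \ell\ne\Q),\qquad\cL<1.7\ \ (F=\C).
\]
For $\Delta_G$ as in Theorem~\ref{thm:unif} we have $\cL<\prod_{j\ge1}\zeta_{\Q(\sqrt5)}(2j)<1.2$, see \cite[\S6.4]{EK}. Inserting these bounds in \eqref{eq:nu} gives, for real $G$:
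\begin{equation}\label{eq:up}
\begin{aligned}
\nu_0/C&<1.83\cdot3^{s/2}&&\text{in types $A_{2m}$ and $E_6$},\\
\nu_0/C&<1.83\cdot3^{m+s/2}&&\text{in type }A_{2m-1},\\
\nu_0/C&<200&&\text{in type }D_4,\\
\nu_0/C&<2^{r^2/2+r+1}&&\text{in type }D_r,\ r\ge5 .
\end{aligned}
\end{equation}
Here and below, $s$ has the value attached to the outer forms with $\ell/k$ quadratic.

\subsection{Lattices defined over $\Q$}

\begin{prop}\label{prop:Q}
If $k=\Q$, then $\nu\ge\nu_0$. Equality holds only if $\Gamma_P$ has the data of $\Gamma_G$.
\end{prop}
\begin{proof}
\emph{Step 1: $\ell$ is the field of Table~\ref{tab:main}.} Then $\nu/\nu_0=\lambda_P/\lambda_0$. If the table lists no prime, Lemma~\ref{lem:ge1} applies. Otherwise \eqref{eq:rec} provides a finite place $v$ with $t_v\ne0$. We may choose it with even local index if $G=\SL_m(\Ha)$, and with $t_v(\omega)\ne0$ if $G=\Spin^*(2r)$. Lemma~\ref{lem:local} and \eqref{eq:vec} give $\lambda(P_v)\ge\lambda_0$, with equality only if $v=p$ and $P_v$ has maximal volume. Two cases need an extra comparison.
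\begin{itemize}
\item For $\Spin(a,b)$ of type $D_r$ with $r\ge5$, we might have $t_v(\omega)\ne0$. But $\lambda^C_{r-1}(2)>\lambda^D_r(2)$. For $r=5$ this reads $189>155$, and for $r\ge6$ it follows from $2^{(r-1)^2/2-2}>4^r/12$.
\item For $\SU(a,b)$ with $a+b=2m\ge6$, an inert $v$ gives $\lambda(P_v)\ge(4^m-1)/3>\lambda_0$. A split $v$ gives $\lambda(P_v)>3^m>\lambda_0$.
\end{itemize}
If $\lambda_P=\lambda_0$, all other $P_v$ are standard by Lemma~\ref{lem:ge1}.

For any other $\ell$ we show that $\nu>\nu_0$. Since $\ell/\Q$ is ramified, Lemma~\ref{lem:H} gives
\[
\nu/C\ge z\,D_\ell^{s/2}\,\cL\,\lambda_P/h_\ell^+ .
\]

\emph{Step 2: $\ell$ is cubic.} Lemma~\ref{lem:class} gives $\nu/C>23^{3/2}\cdot351>200$.

\emph{Step 3: $\ell$ is real quadratic.} Then $G$ is an inner real form, and $\nu/C>9z\,5^{s/2-2}\lambda_P$. In type $E_6$ this exceeds $3\cdot2.3$. For $\SL_m(\Ha)$ with $m\ge3$, it exceeds $2m\cdot2.3\cdot2^{m^2-2}$. For $\Spin(a,b)$ we have $18\cdot5^{r-5/2}>4\cdot2.3\cdot4^r/12$, since $r\ge4$. For $\Spin^*(2r)$ we have $\lambda_P\ge\lambda_0$ by \eqref{eq:rec} and \eqref{eq:vec}, and $18\cdot5^{r-5/2}>4\cdot2.3$.

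\emph{Step 4: $\ell$ is imaginary quadratic and $G\ne\Spin^*(2r)$.} If $D_\ell\ge7$, then
\[
\nu/\nu_0>(7/3)^{s/2-1}/(1.83\,\lambda_0).
\]
This exceeds $1$ if $\lambda_0=1$, because $s\ge5$. It also does if $\lambda_0=\lambda^B_m(3)$, because then $s/2\ge2m+1$.

If $D_\ell=4$, then $\nu/\nu_0>(4/3)^{s/2}\lambda_P/\lambda_0$, which settles the case $\lambda_0=1$. If $\lambda_0=\lambda^B_m(3)$, some finite $t_v$ is nonzero, and Lemma~\ref{lem:local}(a),(b),(d) give $\lambda_P\ge\lambda^B_m(2)$. Then $\nu/\nu_0>(4/3)^{2m+1}(2^m-1)/(3^m-1)>1$.

\emph{Step 5: $\ell$ is imaginary quadratic and $G=\Spin^*(2r)$.} Here $r\ge5$ is odd. Some finite place $v$ has $t_v(\omega)\ne0$, so $\lambda_P\ge\lambda_0$. If $D_\ell\ge7$, then $\nu/\nu_0>\frac34(7/4)^{r-3/2}/1.83>1$.

Let $D_\ell=3$. We claim that $\lambda(P_v)\ge\Pi_{r-1}(2)$. For $v$ inert this is Lemma~\ref{lem:local}(f). For $v$ split it follows from $\Pi_{r-1}(7)/3>\Pi_{r-1}(2)$. For $v=3$ it follows from $\lambda^C_{r-1}(3)>\Pi_{r-1}(2)$. Using \eqref{eq:PiC} we obtain
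\[
\frac\nu{\nu_0}>\frac{31}{32}\cdot\Big(\frac34\Big)^{r-1/2}\cdot2\prod_{j=1}^{(r-1)/2}\frac{4^j+1}{2^{2j-1}+1}.
\]
The right side exceeds $1.6$ for $r=5$. Replacing $r$ by $r+2$ multiplies it by at least $\frac9{16}\cdot\frac{65}{33}>1$.
\end{proof}

\subsection{Lower bounds for $k\ne\Q$}
Write $C=e^{-\gamma\delta}$. Then $\gamma$ is a weighted mean of the numbers $((m+1)\log2\pi-\log m!)/(m+\frac12)$ over the exponents $m$. These numbers decrease with $m$, so finitely many evaluations give the following upper bounds. Types $B_r$ and $C_r$ share the same value.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccccc}
\text{type}&A_3&A_4&A_{\ge5}&B_2&B_3&B_{\ge4}\\
\gamma<&1.875&1.673&1.504&1.848&1.474&1.204\\ \hline
\text{type}&D_4&D_5&D_{\ge6}&G_2&F_4,\,E_r&\\
\gamma<&1.503&1.23&1.015&1.417&0.84&
\end{array}
\]
In low rank we use more precise values: $C>1/4900$ for $A_2$, $C>7.862\cdot10^{-7}$ for $A_3$, $C>9.751\cdot10^{-5}$ for $B_2$, and $C>7.32\cdot10^{-10}$ for $D_4$.

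Let $d\ge2$, and let $D_*\geq 3$ be any number with $D_k\ge D_*7^{d-2}$. By \eqref{eq:d3} and \eqref{eq:d4}, we may take $D_*=3$ if $F=\C$, and $D_*=5$ if $F=\R$.

\emph{Inner forms.} By \eqref{eq:nu} and Lemma~\ref{lem:H},
\begin{equation}\label{eq:inner}
\nu\ge n\,D_k^{\delta-2\epsilon}\,\Phi(k)^\epsilon\, C^d\,\cL\,\lambda_P .
\end{equation}
We bound $\Phi(k)$ by Lemma~\ref{lem:class}, and $D_k$ by \eqref{eq:d3}, \eqref{eq:d4} or $D_*7^{d-2}$. When $d$ increases by one, the resulting bound is multiplied by $7^{\delta-2\epsilon}39^\epsilon C$. Outside type $A$ this factor exceeds $1$. It is greater than $1.3$ in type $B_2$, and otherwise its logarithm exceeds $0.44\,\delta-0.46$. So \emph{only the smallest degree under consideration has to be checked}.

\emph{Outer forms, not of type $A_2$.} Let $\sigma=\min(s,\delta)$, so that $\sigma\ge5$. If $\ell/k$ is quadratic, then
\[
\nu\ge D_k^\delta\,\dd^{\sigma/2}C^d/h_\ell^+=D_k^{\delta-\sigma}D_\ell^{\sigma/2-2}\,\Phi(\ell)\,C^d .
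\]
By \eqref{eq:d2} and Lemma~\ref{lem:class},
\begin{equation}\label{eq:outer}
\nu\ge D_*^{\delta-\sigma}\,117^{\sigma/2}\,C^2g^{d-2},\qquad g=7^{\delta-\sigma}\,9^{\sigma-4}\,39^2\,C .
\end{equation}
Here $g>1$, since $\log g>(1.945-\gamma)\delta-0.21$. For a triality form, $\nu\ge D_k^8\Phi(\ell)C^d$. As $7^8\cdot39^3C>1$, this is at least $D_*^8\cdot9\cdot39^4C^2>D_*^7\,117^{7/2}C^2$. Thus in all these cases
\begin{equation}\label{eq:outer2}
\nu\ge D_*^{\delta-\sigma}\,117^{\sigma/2}\,C^2 .
\end{equation}

\subsection{Complex groups}

\begin{prop}\label{prop:C}
If $F=\C$, then $\nu\ge\nu_0$. Equality holds only if $\Gamma_P$ has the data of $\Gamma_G$.
\end{prop}
\begin{proof}
We have $\nu_0<1.7\,n\,3^\delta C^2$.

Let $\G$ be outer. Outside type $A_2$, \eqref{eq:outer2} gives $\nu\ge3^\delta13^{\sigma/2}C^2$, which exceeds $\nu_0$ because $n\le\sigma$. In type $A_2$ the field $\ell$ is totally complex. Lemma~\ref{lem:class} then gives
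\[
\nu\ge\Phi(\ell)\,C^d\ge500\,(4900\,C)^{d-2}C^2>1.7\cdot3^5C^2>\nu_0 .
\]

Let $\G$ be inner with $d\ge3$, so that it is not of type $A$. By \eqref{eq:inner} and \eqref{eq:d3},
\[
\nu/\nu_0>(23/3)^\delta(351/529)^\epsilon\,C/1.7 .
\]
In type $B_2$ the numerator exceeds $1.71$. In the other types its logarithm exceeds $0.53\,\delta-0.83>2$.

Let $\G$ be inner with $d=2$. If $D_k\ge4$, then $\nu/\nu_0>(D_k/3)^{\delta-\epsilon}/1.7>1$, since $\delta-\epsilon\ge3$. If $D_k=3$, then $\nu/\nu_0=\lambda_P$. All residue fields have $q\ge3$, and Lemma~\ref{lem:ge1} concludes.
\end{proof}

\subsection{Real groups of types $A$, $D$ and $E_6$}

\begin{prop}\label{prop:ADE}
Let $G\ne\SU(2,2)$ be real of type $A$, $D$ or $E_6$. If $k\ne\Q$, then $\nu>\nu_0$.
\end{prop}
\begin{proof}
If $\G$ is outer, \eqref{eq:outer2} gives
\[
\log(\nu/C)>(1.609-\gamma)\,\delta+0.771\,\sigma .
\]
If $\G$ is inner, it has type $D_r$ with $r$ even, and \eqref{eq:inner} gives
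\[
\log(\nu/C)>(1.609-\gamma)\,\delta-0.66 .
\]
The next table compares these bounds with \eqref{eq:up}. For $A_{2m}$ it uses $\sigma=\delta\ge12$ and $s\le7\delta/6$. For $A_{2m-1}$ one has $\delta=2m^2-\frac12$ and $\sigma=s=2m^2-m-1$. For $D_r$ one has $\delta=r^2-r/2$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{lll}
\hline
\text{type}&\log(\nu/C)>&\log(\nu_0/C)<\\ \hline
A_{2m},\ m\ge2&0.707\,\delta&0.642\,\delta+0.61\\
A_{2m-1},\ m\ge3&0.105\,\delta+0.771\,s&0.55\,s+1.1\,m+0.61\\
D_4\text{ outer}&6.8&5.3\\
D_5&15&13\\
D_r,\ r\ge6&0.594\,\delta-0.66&0.694\,(r^2/2+r+1)\\
E_6&49&15\\ \hline
\end{array}
\]
In each row the first bound exceeds the second at the smallest rank, and the difference grows with the rank.

It remains to treat inner type $D_4$, where $G$ is $\Spin(4,4)$ or $\Spin(6,2)$. If $d\ge3$, then \eqref{eq:inner} gives $\nu/C>4\cdot49^{10}\cdot351^2C^2>200$. If $d=2$ and $D_k\ge8$, it gives $\nu/C>4\cdot8^{10}\cdot81\,C>200$. If $k=\Q(\sqrt5)$, then $\nu/C>4\cdot5^{14}C\lambda_P>17\lambda_P$, whereas $\nu_0/C<9.2\,\lambda_0$. Finally $\lambda_P\ge\lambda_0$. This is clear for $\Spin(4,4)$. For $\Spin(6,2)$ it follows from \eqref{eq:rec} and Lemma~\ref{lem:local}(e), because $\Spin(8)$ has trivial invariant.
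\end{proof}

\begin{prop}\label{prop:su22}
Let $G=\SU(2,2)$ and $k\ne\Q$. Then $\nu\ge\nu_1$. Equality holds only if $\Gamma_P$ has the data of $\Delta_G$.
\end{prop}
\begin{proof}
Here $\G$ is outer, $\ell$ is totally complex, $\delta=15/2$ and $\sigma=5$. By \eqref{eq:su22}, $\nu_1<2.25\cdot10^7C^2$.

If $d\ge3$, we take $D_*=7$ in \eqref{eq:outer}. Since $g>1.39$, we get $\nu>1.39\cdot819^{5/2}C^2>2.6\cdot10^7C^2$. If $d=2$ and $D_k\ge8$, we take $D_*=8$ and get $\nu\ge936^{5/2}C^2>2.6\cdot10^7C^2$.

Let $k=\Q(\sqrt5)$. The integer $\dd\ge117/25$ is the norm of an ideal of $k$, so $\dd=5$ or $\dd\ge9$. In particular $\ell/k$ is ramified, and $|H|\le h_\ell$. If $\dd\ge9$, then
\[
\nu\ge2\cdot5^{5/2}D_\ell^{1/2}\,\Phi(\ell)\,C^2\ge2\cdot5^{5/2}\cdot15\cdot117^2\,C^2>2.29\cdot10^7C^2 .
\]
If $\dd=5$, then $\ell=\Q(e^{2\pi i/5})$, the only quartic field of discriminant $125$. In this case $\nu/\nu_1=\lambda_P$, and Lemma~\ref{lem:ge1} concludes.
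\end{proof}

\subsection{The minimality of $\Delta_G$ in the remaining types}

\begin{prop}\label{prop:unif}
Let $G$ be as in Theorem~\ref{thm:unif}, and $k\ne\Q$. Then $\nu\ge\nu_1$. Equality holds only if $\Gamma_P$ has the data of $\Delta_G$.
\end{prop}
\begin{proof}
If $\lambda_1\ne1$, let $\lambda^*$ be the function among $\lambda^B_r$, $\lambda^C_r$, $\lambda^E$ that corresponds to the type of $G$. Otherwise put $\lambda^*=1$. Then $\nu_1<1.2\,n\,5^\delta C^2\lambda^*(4)$. Note that $\delta\ge5$, and that $\delta\ge r^2+r/2$.

Let $k=\Q(\sqrt5)$. Then $\nu/\nu_1=\lambda_P/\lambda_1$, and $(2)$ is the only place with $q\le4$. The claim follows from \eqref{eq:rec} and Lemmas~\ref{lem:ge1} and \ref{lem:local}.

Let $d=2$ and $D_k\ge8$. We have $D_k^\delta/h_k^+\ge8^\delta$. For $D_k\le13$ this follows from the listed class numbers, and for $D_k\ge17$ from Lemma~\ref{lem:class}. Also $\lambda_P\ge\lambda^*(2)$ by \eqref{eq:rec}. So it suffices to show
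\[
1.6^\delta>1.2\,\lambda^*(4)/\lambda^*(2).
\]
The quotient $\lambda^*(4)/\lambda^*(2)$ is at most $5$ for $r=2$, at most $91.8$ for $r=3$, and less than $2^{r(r+1)/2+1}$ for $r\ge4$. The left side exceeds $10$, $139$ and $2^{0.678(r^2+r/2)}$ respectively, which is enough.

Let $d\ge3$. We claim that $\nu>1.03\,n\,49^\delta C^3$.
\begin{itemize}
\item If $D_k=49$, then $h_k^+=1$, and the primes of norm $7$ and $8$ give $\cL>1.03$.
\item If $D_k=81$, then $h_k^+=1$ and the claim is clear.
\item For the other cubic fields, \eqref{eq:inner} gives $\nu\ge351\,n\,148^{\delta-2}C^3$, which suffices as $\delta\ge5$.
\item If $d\ge4$, then \eqref{eq:inner} and \eqref{eq:d4} give $\nu\ge117^2\,n\,725^{\delta-2}C^4$. The quotient of this bound by $n\,49^\delta C^3$ has logarithm greater than $(2.694-\gamma)\delta-3.65>0.5$.
\end{itemize}
It remains to check that $1.03\cdot9.8^\delta C>1.2\,\lambda^*(4)$. In type $B_2$ the left side exceeds $9.07$ and the right side is $9$. In type $G_2$ the left side exceeds $400$ and the right side is $1.2$. For $r=3$ the left side exceeds $4800$ and the right side is less than $2000$. For $r\ge4$ the left side exceeds $e^{1.07\delta}$ and the right side is less than $4^{r(r+1)/2}$.
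\end{proof}

\subsection{Comparison of $\Gamma_G$ and $\Delta_G$}
Let $G$ be as in Theorem~\ref{thm:unif}, and let $\psi_5$ be the character of $\Q(\sqrt5)$. Then
\[
\frac{\nu_1}{\nu_0}=\frac{\lambda_1}{\lambda_0}\prod_{i=1}^r\beta(m_i),\qquad
\beta(m)=\tfrac12|L(-m,\psi_5)|=\frac{5^{m+1/2}\,m!}{(2\pi)^{m+1}}\,L(m+1,\psi_5).
\]
For $m=1,3,5,7$ one has $\beta(m)=\frac15$, $1$, $\frac{67}5$, $361$. For odd $m\ge7$ one has $\beta(m)>2^m$.

In types $G_2$, $F_4$ and $E_8$ the product exceeds $1$ and $\lambda_0=1$. In type $E_7$ it exceeds $2^{50}$, while $\lambda_0<2^{28}$. In types $B_r$ and $C_r$ we have $\lambda_0\le\Pi_r(2)/2$. For $r=4$ this is less than $298$, and the product exceeds $967$. For $r\geq5$ each new factor $\beta(2r-1)$ is larger than $2^r+1$. So $\nu_1>\nu_0$ in all these cases.

For $\Sp_4(\R)$ the ratio $\nu_1/\nu_0$ is $3/2$. For $\Sp_6(\R)$, $\Spin(4,3)$ and $\Spin(5,2)$ we have $\lambda_1\ge\lambda_0$, so the ratio is at least $67/25$. For $\Sp(2,1)$ it equals $\frac{67}{25}\cdot\frac2{35}=\frac{134}{875}$.

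Together with Lemma~\ref{lem:iso}, equation \eqref{eq:su22} and Propositions~\ref{prop:Q}--\ref{prop:unif}, this proves Theorems~\ref{thm:nonunif}--\ref{thm:unif}, apart from the number of conjugacy classes. It also shows that a lattice attaining one of the minima is some $\Gamma_P$ with the data of $\Gamma_G$, respectively of $\Delta_G$. In particular, a uniform lattice with $d=f$ is strictly larger than $\Gamma_G$. Indeed, the proof of Lemma~\ref{lem:iso} applies to every group with the data of $\Gamma_G$.

\section{Proof of the uniqueness}\label{sec:unique}

\subsection{Counting the conjugacy classes}
Let two lattices both have the data of $\Gamma_G$, or both those of $\Delta_G$. They are given by $k$-groups $\G,\G'$, collections $P,P'$, and isomorphisms $\iota,\iota'$ from $\G(k_{v_0})$, $\G'(k_{v_0})$ onto $G$. The data are stable under $\Gal(k/\Q)$. We may therefore assume that $v_0$ is the same place for both groups, and that $\iota^{-1}\iota'$ is holomorphic if $F=\C$.

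Both groups are inner twists of the same $\mathcal G$. As $\ell\otimes k_{v_0}$ is a field, every symmetry of the Dynkin diagram defined over $k_{v_0}$ is defined over $k$. So we can choose the two twistings in such a way that $\iota^{-1}\iota'$ becomes inner. The resulting classes in $H^1(k,\overline{\mathcal G})$ then agree at $v_0$. They agree at a compact place, since only one class there gives the compact form. They agree at the finite places by \eqref{eq:rec}. Hence the classes are equal. We may thus assume that $\G'=\G$ and $\iota'=\iota\circ\mathrm{Int}(g_0)$, with $g_0\in\aG(k_{v_0})$.

By Lemma~\ref{lem:kott} and Poitou--Tate duality \cite[\S8.6]{NSW}, the cokernel of
\[
H^1(k,Z)\longrightarrow\bigoplus_{v\mid\infty}H^1(k_v,Z)\ \oplus\ \bigoplus_{v\nmid\infty}\Omega_v
\]
embeds in the dual of $H$. Here $H=0$, so the map is onto.

Suppose that $P_v$ and $P'_v$ are conjugate under $\aG(k_v)$ for all finite $v$. Choose $x\in H^1(k,Z)$ that equals $\partial g_0$ at $v_0$, is trivial at the other infinite place if there is one, and carries the type of each $P'_v$ to the type of $P_v$. By the Hasse principle for $\G$, we have $x=\partial g$ for some $g\in\aG(k)$. By strong approximation we can multiply $g$ by an element of $\G(k)$ so that $gP'g^{-1}=P$. Since $\partial(g_0g^{-1})$ is trivial at $v_0$, the element $g_0g^{-1}$ lifts to $\G(k_{v_0})$. Hence the two lattices are conjugate in $G$.

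By Sect.~\ref{sec:local}, the assumption on $P_v$ and $P_v'$ always holds, with one exception: $G=\SU(a,b)$ with $a+b$ odd, at $v=3$. There we have two standard types, and so at most two conjugacy classes. Suppose that an automorphism of $G$ carries a lattice of one type to a lattice of the other. By Borel's density theorem it is a $\Q$-automorphism of $\G$. The subgroup $P_3$ is the closure of $\Gamma_P\cap\G(\Q)$, so this automorphism would exchange the two types. This is impossible, as the local diagram at $3$ has no symmetry. The proof of Theorems~\ref{thm:nonunif}--\ref{thm:unif} is complete.

\subsection{The proof of Corollary~\ref{cor:orb}}
Let $\Gamma\subset G$ be a lattice of minimal covolume. We have just seen that $\Aut(G)$ preserves its conjugacy class. So the normalizer of $\Gamma$ in $\Aut(G)$ meets every connected component. By maximality, it meets the identity component in the image of $\Gamma$.

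Any lattice of $\Aut(G)$ contains its intersection with the identity component with index at most $|\pi_0(\Aut(G))|$. Hence the normalizer of $\Gamma$ gives an orbifold of minimal volume. Conversely, a lattice of $\Aut(G)$ with the same covolume meets the identity component in the image of a minimal lattice of $G$, and equals the normalizer of that lattice. The corollary now follows from Theorems~\ref{thm:nonunif} and \ref{thm:all}.\qed

\end{document}
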